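\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{proof}{\noindent{\bf Proof}.}{\hfill $\Box$ \vspace*{4mm}}

\def\div{{\rm div}\,}
\def\curl{{\rm curl}\,}
\def\vol{{\rm vol}}
\def\p{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\F{\mathcal{F}}
\def\P{\mathcal{P}}
\def\K{\mathcal{K}}
\def\A{\mathcal{A}}
\def\Z{\mathcal{Z}}
\def\W{\mathcal{W}}
\def\Lie{\mathcal{L}}
\def\X{\mathbf{X}}

\begin{document}

\begin{center}
{\LARGE \bf Global nonlinear stability of expanding\\[4pt] relativistic plasma-vacuum interfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{5mm}
\centerline{\bf \large Abstract}
\noindent We prove a global existence theorem for the three-dimensional plasma-vacuum interface problem of ideal relativistic magnetohydrodynamics, with the ultrarelativistic equation of state and the full Maxwell equations in vacuum. We find an infinite-dimensional family of explicit finite energy solutions in which a toroidal body of plasma contracts, bounces and then expands forever. Each of them is nonlinearly stable for all times under small perturbations without any symmetry. The perturbed flow develops neither shocks nor interface singularities, its Lorentz factor grows like $t$, and its pressure decays like $t^{-4}$.

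\section{Introduction}
\label{sec:1}

An ideal plasma in Minkowski space-time obeys the system of relativistic magnetohydrodynamics (RMHD) \cite{An}:
\begin{equation}
\nabla_{\alpha}T^{\alpha\beta}=0,\qquad dF=0,\qquad i_uF=0. \label{rmhd}
\end{equation}
The metric is $g={\rm diag}\,(-1,1,1,1)$, $u=\Gamma(1,v)$ is the 4-velocity, $\Gamma=(1-|v|^2)^{-1/2}$, and $i$ is the interior product. The Faraday form is $F=(H\times v)\wedge dt+i_H\vol$, where $H$ is the magnetic field and $\vol$ is the spatial volume form. In this paper the plasma is {\it ultrarelativistic}, i.e., its energy density is three times the pressure $p$. Then the particle density decouples from \eqref{rmhd}, and
\[
T^{\alpha\beta}=4p\,u^{\alpha}u^{\beta}+p\,g^{\alpha\beta}+F^{\alpha\gamma}{F^{\beta}}_{\gamma}-\tfrac12\la F,F\ra g^{\alpha\beta},\qquad \la F,F'\ra:=\tfrac12F_{\alpha\beta}F'^{\alpha\beta}.
\]

The plasma fills a compact region $\Omega^+(t)$. In its complement $\Omega^-(t)$ the electric and magnetic fields $E$ and $\mathcal{H}$ satisfy the Maxwell equations
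\begin{equation}
d\F=0,\qquad d{*}\F=0,\qquad \F=E\wedge dt+i_{\mathcal{H}}\vol. \label{max}
\end{equation}
By the {\it trace} of a differential form on a hypersurface we mean its pullback. With the total pressure $q=p+\frac12\la F,F\ra$, the conditions on the space-time interface are
\begin{equation}
u\ \mbox{is tangent},\qquad q=\tfrac12\la\F,\F\ra,\qquad F\ \mbox{and}\ \F\ \mbox{have zero trace}. \label{bc}
\end{equation}
In terms of the spatial unit normal $n$, they say that the interface moves with the plasma and that $2q=|\mathcal{H}|^2-|E|^2$, $H\cdot n=\mathcal{H}\cdot n=0$, $n\times E=(v\cdot n)\mathcal{H}$. A solution is called {\it smooth} if the interface is $C^\infty$, all fields are $C^\infty$ up to the interface, and $p>0$ up to the interface.

Problem \eqref{rmhd}--\eqref{bc}, with a general equation of state, was posed by {\sc Trakhinin} \cite{T12}. He estimated solutions of the linearized problem when $H$ and $\mathcal{H}$ are not collinear on the interface and the electric field seen by the plasma is small. He also showed that a large electric field can cause violent instability. {\sc Secchi}, {\sc Trakhinin} \& {\sc Wang} \cite{STW} recently made the stability condition quantitative and proved local-in-time existence in two space dimensions. They leave existence in three dimensions as an open problem. Local existence in three dimensions is known when the vacuum field is absent \cite{TW}, and for the nonrelativistic model without displacement current \cite{ST}. For a nonrelativistic plasma coupled to \eqref{max} there are linear estimates \cite{CDS,MT}.

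Global results are available for other models. Expanding gases without magnetic field were studied by {\sc Sideris} \cite{Si}, {\sc Had\v{z}i\'c} \& {\sc Jang} \cite{HJ} and {\sc Shkoller} \& {\sc Sideris} \cite{ShS}, and in the relativistic spherically symmetric case by {\sc Disconzi}, {\sc Hu} \& {\sc Luo} \cite{DHL}. {\sc Cai} \cite{Cai} treated a two-dimensional incompressible plasma without displacement current.

Here we solve the nonlinear three-dimensional problem \eqref{rmhd}--\eqref{bc} {\it globally in time}. We write down a family of expanding plasma tori which depends on two arbitrary functions. We then prove that all compatible data close to one of them launch a unique smooth solution for $t\in\mathbb{R}$, and we describe its asymptotics (Theorem \ref{t1}). The perturbation needs no symmetry, it may carry an electric charge, and the normal speed of the interface may change sign. The tori themselves need not be small or thin, and they are not subject to any condition of energy principle type.

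The link between infinite and finite time is the conformal compactification of {\sc Penrose} \cite{Pe}. Its use for global existence goes back to {\sc Choquet-Bruhat} \& {\sc Christodoulou} \cite{CBC}, and it was applied to radiation fluids without boundary in \cite{LV}. The velocity field of our tori is that of the unbounded conformal flow in \cite{FGMP}. What we exploit is that the whole free boundary problem is conformally invariant, and that the sphere $S^3$ carries self-confined equilibria with non-collinear fields.

Most of the work lies in the existence theory near such an equilibrium. We use a Lagrangian description (cf. \cite{Ne}) and, as in \cite{BFKK}, write the linearized problem for a displacement and a vector potential. From \cite{T12} we take the idea that non-collinearity controls the interface and lets one absorb a small electric field. A special extension of the interface perturbation (Proposition \ref{p:ext}) turns the linearized problem into a second-order evolution equation with a coercive energy, which we can solve. As usual in characteristic problems \cite{Chen}, a normal derivative costs several tangential ones. We handle this by a variant of {\sc Moser}'s iteration \cite{Mo} with three Newton steps between consecutive smoothings.

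Section \ref{sec:2} contains the explicit solutions and the main theorem. In Sections \ref{sec:3} and \ref{sec:4} we fix the domain and linearize. The linear theory occupies Sections \ref{sec:5} and \ref{sec:6}, and the iteration is carried out in Section \ref{sec:7}. The proof is completed in Section \ref{sec:8}, and Section \ref{sec:9} comments on its scope.

\section{Expanding plasma tori and main result}
\label{sec:2}

Let $\tilde g=\omega^2g$, $\tilde p=\omega^{-4}p$, $\tilde u=\omega^{-1}u$, and leave $F$ and $\F$ unchanged. Then $\widetilde T^{\alpha\beta}=\omega^{-6}T^{\alpha\beta}$. Since $T$ is trace-free, $\widetilde\nabla_\alpha\widetilde T^{\alpha\beta}=\omega^{-6}\nabla_\alpha T^{\alpha\beta}$. The Hodge star on 2-forms does not change, and both sides of the pressure balance are multiplied by $\omega^{-4}$. Hence problem \eqref{rmhd}--\eqref{bc} is conformally invariant.

We put $r=|x|$, $\la s\ra=(1+s^2)^{1/2}$ and
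\[
\omega=\frac{2}{\la t+r\ra\la t-r\ra},\qquad \tau\pm\vartheta=2\arctan(t\pm r),
\]
\[
y=\omega\Bigl(x^1+{\rm i}x^2,\ x^3+{\rm i}\,\frac{1+t^2-r^2}{2}\Bigr)\in S^3\subset\mathbb{C}^2 .
\]
Here $\vartheta$ is the distance from $y$ to $(0,{\rm i})$, and $\sin\tau=\omega t$, $\sin\vartheta=\omega r$, $\omega=\cos\tau+\cos\vartheta$. The map $(t,x)\mapsto(\tau,y)$ identifies Minkowski space-time with the part $\mathcal{M}=\{|\tau|+\vartheta<\pi\}$ of the cylinder $\mathbb{R}\times S^3$, and $\tilde g=-d\tau^2+g_{S^3}$.

On $S^3$ we use the coordinates $y=(e^{{\rm i}\phi_1}\cos\theta,\,e^{{\rm i}\phi_2}\sin\theta)$, in which
\[
g_{S^3}=d\theta^2+\cos^2\theta\,d\phi_1^2+\sin^2\theta\,d\phi_2^2,\qquad 0\le\theta\le\pi/2 .
\]
For $\theta_0\in(0,\pi/2)$ the torus $\Sigma=\{\theta=\theta_0\}$, with normal $n=\p_\theta$, splits $S^3$ into the solid tori $D^+=\{\theta\le\theta_0\}$ and $D^-=\{\theta\ge\theta_0\}$. By an {\it equilibrium} we mean a smooth function $\bar p>0$ and a smooth vector field $\bar H$ on $D^+$, together with a constant $\mu$, such that
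\begin{equation}
\begin{array}{ll}
\nabla\bar p=\curl\bar H\times\bar H,\quad \div\bar H=0&\mbox{in }D^+,\\[4pt]
\bar H\cdot n=0,\quad 2\bar p+|\bar H|^2=\mu^2/\sin^2\theta_0,\quad \bar H\cdot\p_{\phi_1}\neq0\quad&\mbox{on }\Sigma.
\end{array}
\label{equil}
\end{equation}
The field $\bar{\mathcal{H}}=\mu\nabla\phi_2$ is smooth, curl-free and divergence-free in $D^-$, and tangent to $\Sigma$. Therefore $\bar p$, $\p_\tau$, $\bar F=i_{\bar H}\vol$ and $\bar\F=i_{\bar{\mathcal{H}}}\vol$ form a static solution of \eqref{rmhd}--\eqref{bc} on the cylinder. Since $\mu\ne0$, the last condition in \eqref{equil} means that $\bar H$ and $\bar{\mathcal{H}}$ are nowhere collinear on $\Sigma$.

There are many equilibria. Take any smooth even functions $h_1,h_2$ with $h_2(0)=0$ and $h_1(\theta_0)\ne0$, and set
\[
\bar H=h_1(\theta)\nabla\phi_1+h_2(\theta)\nabla\phi_2,\qquad \frac{d\bar p}{d\theta}=-\frac{h_1h_1'}{\cos^2\theta}-\frac{h_2h_2'}{\sin^2\theta}.
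\]
Choose the constant of integration so that $\bar p>0$, and find $\mu$ from \eqref{equil}. In the simplest example $\bar p$ and $h_1$ are constant and $h_2=0$.

Restricted to $\mathcal{M}$, an equilibrium becomes a global smooth finite energy solution of \eqref{rmhd}--\eqref{bc} in Minkowski space-time, which we call the {\it background}:
\begin{equation}
\Omega^+(t)=\bigl\{\omega\,|x^1+{\rm i}x^2|\ge\cos\theta_0\bigr\},\quad v=\frac{2t\,x}{1+t^2+r^2},\quad p=\omega^4\bar p,\quad F=\bar F,\quad \F=\bar\F . \label{back}
\end{equation}
At $t=0$ the plasma is at rest and fills a round solid torus of revolution.

Fix $b>0$ with $0<\theta_0-b<\theta_0+b<\pi/2$. To allow a total charge, fix a cut-off $\chi(\vartheta)$ which equals 1 near $\vartheta=\pi$ and is supported in $\{\vartheta>\pi/2\}\cap\{\theta>\theta_0+b\}$. For $Q\in\mathbb{R}$ let
\[
\F_Q=Q\,\chi\,r^{-2}\,dr\wedge dt=Q\,\chi\,\sin^{-2}\vartheta\;d\vartheta\wedge d\tau .
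\]
This truncated Coulomb field is closed. The form $d{*}\F_Q$ vanishes near $\vartheta=\pi$, so it is a smooth $\tau$-independent 3-form on $S^3$, supported in $\{\theta>\theta_0+b\}$.

Smooth initial data at $t=0$ are called {\it compatible} if they are attained by a smooth interface and smooth fields which satisfy \eqref{rmhd}--\eqref{bc} to infinite order at $t=0$. This is necessary for a smooth solution to exist. The data are {\it $(k,\delta)$-close} to the background if there are a number $Q$ and a diffeomorphism $\iota$ of $\mathbb{R}^3$ with the following properties.
\begin{itemize}
\item The map $\iota$ sends the background torus onto $\Omega^+(0)$ and is the identity outside a ball fixed once and for all. Moreover, $|Q|+\|\iota-{\rm id}\|_{C^k}\le\delta$.
\item Let $\Phi$ be the difference between $(p,v,H)\circ\iota$, or $(E-Q\chi x/r^3,\mathcal{H})\circ\iota$, and its background value at $t=0$. Then $\Phi$ is a Schwartz function on its domain, and $\la r\ra^k|\p^\gamma\Phi|\le\delta$ for $|\gamma|\le k$.
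\end{itemize}

\begin{theorem}
Let an equilibrium \eqref{equil} and an integer $l\ge1$ be given. There exist $k$, $\delta_0>0$ and $C$ such that, for all compatible data which are $(k,\delta)$-close to the background \eqref{back} with $0<\delta\le\delta_0$, problem \eqref{rmhd}--\eqref{bc} has a smooth solution for all $t\in\mathbb{R}$. Any smooth solution with these data on a time interval containing $0$ coincides with it. Moreover:

{\rm (a)} There is a diffeomorphism $\X(\tau,y)=(\tau,X(\tau,y))$ of $[-\pi,\pi]\times S^3$ such that the plasma and the vacuum occupy $\mathcal{M}\cap\X([-\pi,\pi]\times D^\pm)$. The fields $\tilde p,\tilde u,F$ and $\F-\F_Q$ extend smoothly to the respective sets $\X([-\pi,\pi]\times D^\pm)$, and
\[
\|\X-{\rm id}\|_{C^l}+\|\X^*(\tilde p,\tilde u,F)-(\bar p,\p_\tau,\bar F)\|_{C^l}+\|\X^*(\F-\F_Q)-\bar\F\|_{C^l}\le C\delta .
\]

{\rm (b)} For every $t$ the set $\Omega^+(t)$ is a smooth solid torus in the shell $|\,r-|t|\,|\le C$, and
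\[
C^{-1}\le\la t\ra^4p\le C,\qquad C^{-1}\le\Gamma/\la t\ra\le C\qquad\mbox{in }\Omega^+(t),
\]
\[
|E|+|\mathcal{H}|\le C\la |t|+r\ra^{-1}\la |t|-r\ra^{-3}+C|Q|\la |t|+r\ra^{-2}\qquad\mbox{in }\Omega^-(t).
\]

{\rm (c)} In the variables $(1/t,\ |t|-r,\ x/r)$, the interface and the functions $t^4p$, $\Gamma/t$, $tH$, $tE$, $t\mathcal{H}$ extend smoothly to $t=\pm\infty$. In particular, $\Omega^+(t)$ converges to smooth solid tori in $\mathbb{R}\times S^2$.
\label{t1}
\end{theorem}

\begin{remark}{\rm
Apart from the divergence constraints, compatibility restricts only the Taylor coefficients of the data on the initial interface. For instance, arbitrary perturbations of $p,v$ and arbitrary divergence-free perturbations of $H,E,\mathcal{H}$ are compatible if they are supported away from the interface.}
\end{remark}

\section{Reduced problem in a fixed domain}
\label{sec:3}

Until Section \ref{sec:8} we work on the cylinder and drop tildes. Let
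\[
\mathcal{Q}^\pm=[0,\pi]\times D^\pm,\qquad \mathcal{S}=[0,\pi]\times\Sigma .
\]
Tensor fields are identified with their components in a global orthonormal frame $\p_\tau,e_1,e_2,e_3$, and $B\zeta$ denotes the componentwise derivative of $\zeta$ along a vector field $B$. A function is {\it flat} if it vanishes to infinite order at $\tau=0$. We write $i_\tau=i_{\p_\tau}$, call a form {\it spatial} if $i_\tau$ annihilates it, and denote by $d_y$ the differential on $S^3$. Every closed form $\Phi$ satisfies
\begin{equation}
\Phi=\Phi_0+d\int_0^\tau i_\tau\Phi\,d\tau, \label{homot}
\end{equation}
where $\Phi_0$ is the trace of $\Phi$ on $\{\tau=0\}$, extended independently of $\tau$.

Fix $\chi_0\in C_0^\infty([0,b))$ equal to 1 near 0. We extend functions from $D^+$ to $S^3$ by {\sc Seeley}'s operator \cite{Se},
\[
(\mathcal{E}\eta)(\theta_0+z)=\sum_{j\ge0}c_j\,\chi_0(2^jz)\,\eta(\theta_0-2^jz),\qquad z>0,
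\]
where $\sum c_j(-2^j)^m=1$ and $\sum|c_j|2^{jm}<\infty$ for all integers $m\ge0$. It is bounded in every $C^m$.

The unknown is $U=(\eta,A)$. Here $\eta$ is a $\tau$-dependent vector field on $D^+$, and $A$ is a spatial 1-form on $\mathcal{Q}^-$ which is always required to have zero trace on $\mathcal{S}$. The problem also contains three $\tau$-independent {\it parameters}: a function $\nu>0$ on $D^+$, a divergence-free vector field $B$ on $D^+$ tangent to $\Sigma$, and a closed 2-form $G_0$ on $D^-$ with zero trace on $\Sigma$. We set
\[
X(\tau,y)=\exp_y(\mathcal{E}\eta),\qquad v=\p_\tau X,\qquad w=dX(B),\qquad G=G_0+dA,
\]
and let $J$ be the Jacobian of $X(\tau,\cdot)$. For $\eta$ small in $C^1$, the map $\X=(\tau,X)$ is a diffeomorphism, equal to the identity for $\theta\ge\theta_0+b$. On $\mathcal{Q}^-$, the operations $*$ and $\la\,,\ra$ will refer to the metric $\X^*g$. The physical fields are
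\begin{equation}
p\circ\X=\Bigl(\frac{\nu}{J\Gamma}\Bigr)^{4/3},\quad u\circ\X=\Gamma(\p_\tau+v),\quad \X^*F=i_B\vol,\quad \X^*(\F-\F_Q)=G, \label{fields}
\end{equation}
so that $H\circ\X=w/J$. The equilibrium corresponds to $U=0$ and $(\nu,B,G_0)=(\bar p^{3/4},\bar H,\bar\F)$.

We introduce the Lagrangian
\[
L(v,w,J)=-3\nu^{4/3}J^{-1/3}(1-|v|^2)^{2/3}-\frac{|w|^2-|v\times w|^2}{2J},
\]
whose derivative $L_J$ equals $q$. Let $D_\tau$ and $D_B$ be the covariant derivatives of vector fields along $X$ in the directions $\p_\tau$ and $B$. Let $\nabla^Xq=(\nabla(q\circ X^{-1}))\circ X$. The reduced problem $\P(U)=0$ is
\begin{equation}
\begin{array}{ll}
\P_1(U):=D_\tau L_v+D_BL_w+J\,\nabla^Xq=0\quad&\mbox{in }\mathcal{Q}^+,\\[3pt]
\P_2(U):=i_\tau\,d{*}G=0&\mbox{in }\mathcal{Q}^-,\\[3pt]
\P_3(U):=q-\frac12\la G,G\ra=0&\mbox{on }\mathcal{S}.
\end{array}
\label{red}
\end{equation}

The initial data of Theorem \ref{t1} determine $\eta|_{\tau=0}$ through $X(0,\cdot)=\iota$ on $D^+$. We put $A|_{\tau=0}=0$. Then \eqref{fields} determines the parameters and $\p_\tau U|_{\tau=0}$. These are smooth at the point $\vartheta=\pi$, because a Schwartz field on $\mathbb{R}^3$ becomes a smooth field on $S^3$. The constraint $\div E=0$ says that the trace of $d{*}G$ on $\{\tau=0\}$ is $-d{*}\F_Q$. By \eqref{homot}, every $U$ with these initial values satisfies
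\begin{equation}
d{*}G=-d{*}\F_Q+d\int_0^\tau\P_2(U)\,d\tau . \label{gauss}
\end{equation}

\begin{proposition}
Let $U$ be smooth, small in $C^1$, and have the above initial values. The fields \eqref{fields} solve \eqref{rmhd}--\eqref{bc} off the line $\vartheta=\pi$ if and only if $\P(U)=0$. Every smooth solution with the given data has the form \eqref{fields} as long as its flow is $C^1$-close to the identity.
\label{p:equiv}
\end{proposition}

\begin{proof}
Let $X$ be the flow of $v$ on $D^+$. The equations $dF=0$, $i_uF=0$ and the vanishing of the trace of $F$ mean precisely that $\X^*F=i_B\vol$ with $B$ as above. Under these conditions
\[
u_\beta\nabla_\alpha T^{\alpha\beta}=-4p^{1/4}\nabla_\alpha(p^{3/4}u^\alpha),
\]
which vanishes if and only if $p^{3/4}\Gamma J$ is independent of $\tau$. Differentiating $L$, one finds
\[
T^{0i}=J^{-1}L_{v^i},\qquad T^{ji}=J^{-1}(v^jL_{v^i}+w^jL_{w^i})+q\,\delta^{ij}.
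\]
Since $\p_\tau J=J\,\div v$ and $\div H=0$, the spatial part of $\nabla_\alpha T^{\alpha\beta}$ is $J^{-1}\P_1$. Together with the component along $u$ it gives all four equations. By \eqref{homot}, $\F$ is closed with zero trace if and only if $G=G_0+dA$ with $G_0$ and $A$ as above. By \eqref{gauss}, $d{*}\F=0$ is equivalent to $\P_2=0$. Finally, $\P_3=0$ is the pressure balance.
\end{proof}

\begin{proposition}
For every $m\ge2$ there is $k$ such that, for compatible $(k,\delta)$-close data with small $\delta$, there is a smooth $U_0$ with the above initial values for which $\P(U_0)$ is flat and
\[
\|U_0\|_{C^m}+\|(\nu,B,G_0)-(\bar p^{3/4},\bar H,\bar\F)\|_{C^m}+\|\P(U_0)\|_{C^0}\le C_0\delta .
\]
\label{p:approx}
\end{proposition}

\begin{proof}
The equation $\P_1=0$ can be solved for $\p_\tau^2\eta$ because $L_{vv}>0$ (see \eqref{hess} below). Then $\P_2=0$ can be solved for $\p_\tau^2A$. So the data determine a unique formal power series in $\tau$. Each coefficient depends smoothly on finitely many derivatives of the data and vanishes for the equilibrium. By compatibility and the proof of Proposition \ref{p:equiv}, the coefficients of $A$ have zero trace and $\P_3=0$ holds formally. We sum the series by Borel's method: we keep the terms of degree at most $m$, and cut off the others so close to $\tau=0$ that their sum has $C^m$ norm at most $\delta$.
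\end{proof}

\section{Linearized problem}
\label{sec:4}

Let $U$ be a smooth {\it basic state}, not necessarily a solution, with
\begin{equation}
\|U\|_{C^6}+\|(\nu,B,G_0)-(\bar p^{3/4},\bar H,\bar\F)\|_{C^6}\le\kappa. \label{small}
\end{equation}
The small number $\kappa$ depends only on the equilibrium. A dot denotes the variation in a direction $V=(\dot\eta,\dot A)$. We define
\[
\xi=\dot X,\qquad Y=(dX)^{-1}\xi,\qquad \zeta=JY|_{D^+},\qquad \varphi=\zeta\cdot n|_\Sigma,
\]
and the ``good unknowns'' of {\sc Alinhac} \cite{Al},
\[
\varpi=\dot q-Yq,\qquad f=\dot G-\Lie_YG=d(\dot A-i_YG).
\]
Here $\Lie_Y$ is the space-time Lie derivative.

In the plasma, the covariant variation of $(v,w,J)$ is $\mathcal{D}\zeta:=(D_\tau\xi,D_B\xi,\div\zeta)$. Hence $(\dot L_v,\dot L_w,\dot q)=L''\mathcal{D}\zeta$, where $L''$ is the Hessian of $L$. The variation of $\nabla^Xq$ is $\nabla^X\varpi$ plus the Hessian of $q\circ X^{-1}$ applied to $\xi$. Commuting the variation with $D_\tau$ and $D_B$ gives curvature terms linear in $\xi$. Thus
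\[
\dot\P_1=\mathbb{L}\zeta:=D_\tau\dot L_v+D_B\dot L_w+J\,\nabla^X\varpi+(\div\zeta)\nabla^Xq+\mathcal{C}\xi,
\]
where the matrix $\mathcal{C}$ depends smoothly on derivatives of $\eta$ of order at most 3.

In the vacuum, the variation of the metric $\X^*g$ is its Lie derivative along $Y$. So the variations of $*G$ and $\frac12\la G,G\ra$ are $*f+\Lie_Y{*}G$ and $\la G,f\ra+\frac12Y\la G,G\ra$. On $\Sigma$ we write $Y=J^{-1}\varphi\,n+Y^{\rm tan}$ and obtain
\begin{equation}
\dot\P_2=i_\tau(d{*}f+\Lie_Yd{*}G),\qquad \dot\P_3=\varpi-\la G,f\ra+{\sf a}\varphi+Y^{\rm tan}\P_3, \label{lin23}
\end{equation}
with ${\sf a}=J^{-1}\p_\theta(q-\frac12\la G,G\ra)$. We extend $n$ to $D^-$ as $\chi_0(\theta-\theta_0)\p_\theta$ and put $\beta=J^{-1}i_nG$. Since $G$ has zero trace, the trace of $i_YG$ equals that of $\varphi\beta$.

Omitting the last term of each formula in \eqref{lin23}, we arrive at the following problem for flat $(\zeta,f)$:
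\begin{equation}
\begin{array}{ll}
\mathbb{L}\zeta=s_1&\mbox{in }\mathcal{Q}^+,\\[3pt]
df=0,\quad d{*}f=s_2&\mbox{in }\mathcal{Q}^-,\\[3pt]
f+d(\varphi\beta)\ \mbox{has zero trace},\quad \varpi-\la G,f\ra+{\sf a}\varphi=s_3\quad&\mbox{on }\mathcal{S}.
\end{array}
\label{lin}
\end{equation}
The source $s=(s_1,s_2,s_3)$ is smooth and flat, and the 3-form $s_2$ is closed. A solution of \eqref{lin} comes from a unique flat $V$. Indeed, $\zeta$ determines $\dot\eta$, hence $Y$ on all of $S^3$, and by \eqref{homot} we must take
\begin{equation}
\dot A=\int_0^\tau i_\tau(f+\Lie_YG)\,d\tau . \label{recover}
\end{equation}
This form has zero trace by the first boundary condition in \eqref{lin}.

\section{Energy a priori estimate}
\label{sec:5}

We denote by $\|\cdot\|$ and $(\,,)$ the $L_2$ norm and scalar product at fixed $\tau$, and by $|\cdot|_m$ the norm of $H^m(\Sigma)$. The time derivative of $\varphi$ is not controlled by the energy. For this reason we need an extension of $\varphi$ which uses $\zeta$ in the interior.

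\begin{proposition}
There is a linear operator $\mathcal{R}$ from vector fields on $D^+$ to functions on $D^-$ which preserves smoothness, commutes with translations in $(\phi_1,\phi_2)$, and satisfies
\[
\mathcal{R}\zeta|_\Sigma=\varphi,\qquad \|\mathcal{R}\zeta\|\le C\|\zeta\|,\qquad \|\mathcal{R}\zeta\|_{H^1}\le C(|\varphi|_{1/2}+\|\div\zeta\|).
\]
\label{p:ext}
\end{proposition}

\begin{proof}
Let ${\sf j}=\sin2\theta/\sin2\theta_0$ and $\Lambda=(1-\p_{\phi_1}^2-\p_{\phi_2}^2)^{1/2}$. In coordinate components, ${\sf j}\,\div\zeta=\p_\theta({\sf j}\zeta^\theta)+{\sf j}\sum_i\p_{\phi_i}\zeta^{\phi_i}$. We can therefore define $\mathcal{R}$ by either of the formulas
\begin{align*}
(\mathcal{R}\zeta)(\theta_0+z)&=\chi_0(z)e^{-z\Lambda}\Bigl\{\varphi-\int_{\theta_0-z}^{\theta_0}{\sf j}\,\div\zeta\,d\theta\Bigr\}\\
&=\chi_0(z)e^{-z\Lambda}\Bigl\{({\sf j}\zeta^\theta)(\theta_0-z)-\int_{\theta_0-z}^{\theta_0}{\sf j}\sum_i\p_{\phi_i}\zeta^{\phi_i}\,d\theta\Bigr\}.
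\end{align*}
Consider one Fourier mode in $(\phi_1,\phi_2)$. Each integral is at most $z^{1/2}$ times the $L_2$ norm of its integrand. The $L_2(0,\infty)$ norms of $e^{-z\Lambda}$ and $z^{1/2}e^{-z\Lambda}$ are $(2\Lambda)^{-1/2}$ and $(2\Lambda)^{-1}$. So the first formula gives the $H^1$ bound and the second gives the $L_2$ bound.
\end{proof}

Let $H_0({\rm curl})$ be the closure of the smooth 1-forms supported in the interior of $D^-$ in the norm $\|\alpha\|+\|d_y\alpha\|$. It consists of the forms of finite norm with zero trace. For a function $W=(\zeta,\alpha)$ of $\tau$ with values in $H^1(D^+)\times H_0({\rm curl})$ we put
\[
\psi=\mathcal{R}\zeta,\qquad a=\alpha-\psi\beta,\qquad f=da .
\]
Then $df=0$ and the first boundary condition in \eqref{lin} hold automatically. Conversely, every smooth flat pair $(\zeta,f)$ with these two properties has this form, with $\alpha=\int_0^\tau i_\tau(f+d(\psi\beta))\,d\tau$.

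Primes will mark quantities built from a test function $W'$. Test functions always vanish near $\tau=\pi$. For a regularization parameter $0\le\varepsilon\le1$ we define
\begin{multline*}
\mathfrak{B}(W,W')=\int_{\mathcal{Q}^+}\bigl\{-L''(\mathcal{D}\zeta,\mathcal{D}\zeta')+(Yq)\,\div\zeta'+(Y'q)\,\div\zeta+\mathcal{C}\xi\cdot\xi'+\varepsilon\nabla\zeta\cdot\nabla\zeta'\bigr\}\\
+\int_{\mathcal{Q}^-}J\la f,f'\ra-\int_{\mathcal{S}}{\sf a}\varphi\varphi' .
\end{multline*}
Let $\varepsilon=0$ and let $W$ be smooth and flat. In the plasma we integrate by parts, using $\div B=0$ and $B\cdot n=0$. In the vacuum we use $d(a'\wedge*f)=f'\wedge*f-a'\wedge d{*}f$. Since $G$ has zero trace, the trace of $a'\wedge*f$ equals that of
\[
-J^{-1}\varphi'\,i_n(G\wedge*f)=\varphi'\la G,f\ra\,i_{-n}(d\tau\wedge\vol),
\]
and $-n$ is the outward normal of $D^-$. This gives Green's formula
\begin{equation}
\mathfrak{B}(W,W')=\int_{\mathcal{Q}^+}\mathbb{L}\zeta\cdot\xi'+\int_{\mathcal{Q}^-}a'\wedge d{*}f-\int_{\mathcal{S}}(\varpi-\la G,f\ra+{\sf a}\varphi)\varphi' . \label{green}
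\end{equation}
Accordingly, the weak form of \eqref{lin} and of its regularization is
\begin{equation}
\mathfrak{B}(W,W')=\int_{\mathcal{Q}^+}s_1\cdot\xi'+\int_{\mathcal{Q}^-}a'\wedge s_2-\int_{\mathcal{S}}s_3\varphi' . \label{weak}
\end{equation}

We collect the quantities entering \eqref{weak} in a triple of vector functions on $D^+$, $D^-$ and $\Sigma$:
\[
\K W=(K\zeta;\ \alpha,d\alpha,\psi,d\psi;\ \varphi),\qquad K\zeta=(\p_\tau\zeta,\,B\zeta,\,\div\zeta,\,\zeta,\,\sqrt\varepsilon\,\nabla\zeta).
\]
Then \eqref{weak} reads
\begin{equation}
\int_0^\pi(\A\K W-{\bf s},\K W')\,d\tau=0. \label{weak2}
\end{equation}
Here $\A$ is a triple of matrices depending smoothly on derivatives of $U$ and $\mathcal{E}\eta$ of order at most 3, and ${\bf s}$ is $s$ multiplied by matrices of the same kind. We set
\[
\|W\|_{\mathbb{V}}^2=\|W\|^2+\|B\zeta\|^2+\|\div\zeta\|^2+\varepsilon\|\nabla\zeta\|^2+\|d_y\alpha\|^2+|\varphi|_{1/2}^2 .
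\]
By Proposition \ref{p:ext} and the trace theorem, $\|\K W\|$ is equivalent to $\|\p_\tau W\|+\|W\|_{\mathbb{V}}$. Moreover, $\K W=\K_0\p_\tau W+\K_1W$, where $\K_0$ and $\K_1$ are $\tau$-independent operators, bounded with respect to $\|\cdot\|$ and $\|\cdot\|_{\mathbb{V}}$ respectively. Hence
\[
(\A\K W,\K W')=-{\sf m}(\p_\tau W,\p_\tau W')+{\sf g}(\p_\tau W,W')+{\sf g}(\p_\tau W',W)+{\sf k}(W,W')+(\mathcal{C}\xi,\xi').
\]
The forms ${\sf m}$ and ${\sf k}$ are symmetric. The forms ${\sf m},{\sf g},{\sf k}$ and their $\tau$-derivatives are bounded on $L_2\times L_2$, $L_2\times\mathbb{V}$ and $\mathbb{V}\times\mathbb{V}$ respectively. No constant in this section depends on $\varepsilon$.

\begin{proposition}
If $\kappa$ is small enough, there is $c_0>0$ such that
\[
{\sf m}(W,W)\ge c_0\|W\|^2,\qquad {\sf k}(W,W)\ge c_0\|W\|_{\mathbb{V}}^2-C\|W\|^2
\]
for all $W\in H^1(D^+)\times H_0({\rm curl})$.
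\label{p:coer}
\end{proposition}

\begin{proof}
At the equilibrium, the value of the quadratic form $L''$ on $(\dot v,\dot w,\dot J)$ is
\begin{equation}
4\bar p\,|\dot v|^2+|\dot v\times\bar H|^2-\tfrac43\,\bar p\,\dot J^2-|\dot w-\dot J\bar H|^2. \label{hess}
\end{equation}
Also at the equilibrium, $J\la f,f\ra=|h|^2-|e|^2$ for $f=d\tau\wedge e+h$ with spatial $e$ and $h$. For our basic state the coefficients of both forms change by at most $C\kappa$. Write $\beta=\beta_0\,d\tau+\beta_1$ with $\beta_1$ spatial. Then ${\sf m}(W,W)\ge c(\|\zeta\|^2+\|\alpha-\psi\beta_1\|^2)$, and the first inequality follows from $\|\psi\|\le C\|\zeta\|$.

The form ${\sf k}$ is evaluated on
\[
h=d_y(\alpha-\psi\beta_1),\qquad e=d_y(\psi\beta_0)-\psi\,\p_\tau\beta_1 .
\]
The equilibrium is static and has no electric field, so $\|e\|\le C\kappa\|\psi\|_{H^1}$. Therefore
\begin{equation}
{\sf k}(W,W)\ge c\bigl(\|B\zeta\|^2+\|\div\zeta\|^2+\|h\|^2\bigr)+\varepsilon\|\nabla\zeta\|^2-C\kappa\|\psi\|_{H^1}^2-C\bigl(\|\zeta\|^2+|\varphi|_0^2\bigr). \label{k1}
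\end{equation}

We now estimate $\varphi$. The normal component of a vector field is bounded in $H^{-1/2}(\Sigma)$ by the $L_2$ norms of the field and its divergence. In particular, $|\varphi|_{-1/2}\le C(\|\zeta\|+\|\div\zeta\|)$, and the trace of a closed 2-form is bounded in $H^{-1/2}$ by the $L_2$ norm of the form. We apply the latter to $h$ and to $d_y(i_Bi_\zeta\vol)$. The second form is pointwise at most $C(|B\zeta|+|\div\zeta|+|\zeta|)$, by the formula for $\curl(\zeta\times B)$. The two traces are $-d_y(\varphi\beta_1)$ and $d_y(\varphi\,i_Bi_n\vol)$.

At the equilibrium $\beta_1=-i_{\bar{\mathcal{H}}}i_n\vol$ and $B=\bar H$. By non-collinearity, the 1-forms $\beta_1$ and $i_Bi_n\vol$ are thus uniformly linearly independent on $\Sigma$. So the two traces determine the gradient of $\varphi$ up to a multiple of $\varphi$, and
\begin{equation}
|\varphi|_{1/2}\le C\bigl(\|B\zeta\|+\|\div\zeta\|+\|\zeta\|+\|h\|\bigr). \label{front}
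\end{equation}
By Proposition \ref{p:ext}, the right-hand side of \eqref{front} also bounds $\|\psi\|_{H^1}$, and then $\|d_y\alpha\|$. Since $|\varphi|_0^2\le C\|\psi\|\,\|\psi\|_{H^1}\le C\|\zeta\|\,\|\psi\|_{H^1}$, the second inequality follows from \eqref{k1} for small $\kappa$.
\end{proof}

\begin{proposition}
Let $\mathbb{W}$ be a closed subspace of $H^1(D^+)\times H_0({\rm curl})$. Let $W\in C^\infty([0,\pi];\mathbb{W})$ and $S,S_0\in C^\infty([0,\pi];L_2)$ be flat. Suppose that
\begin{equation}
\mathfrak{B}(W,W')=\int_0^\pi\bigl\{(S,\K W')+(S_0,\zeta')\bigr\}\,d\tau \label{abstract}
\end{equation}
for all test functions with values in $\mathbb{W}$. Then
\begin{equation}
\|\K W(\tau)\|^2\le C\int_0^\tau\bigl(\|\p_\tau S\|^2+\|S_0\|^2\bigr)\,d\tau . \label{energy}
\end{equation}
The same is true for the plasma parts of $\mathfrak{B}$ and $\K$ alone, on the space of $\zeta\in H^1(D^+)$ with $\varphi=0$.
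\label{p:energy}
\end{proposition}

\begin{proof}
For each fixed $W'\in\mathbb{W}$, identity \eqref{abstract} gives
\begin{multline*}
\frac{d}{d\tau}\bigl\{{\sf m}(\p_\tau W,W')-{\sf g}(W',W)\bigr\}+{\sf g}(\p_\tau W,W')+{\sf k}(W,W')+(\mathcal{C}\xi,\xi')\\
=-(\p_\tau S,\K_0W')+(S,\K_1W')+(S_0,\zeta').
\end{multline*}
We expand the derivative and then take $W'=\p_\tau W(\tau)$. The two terms ${\sf g}(\p_\tau W,\p_\tau W)$ cancel, so
\[
\frac{d}{d\tau}\bigl\{{\sf m}(\p_\tau W,\p_\tau W)+{\sf k}(W,W)+C\|W\|^2-2(S,\K_1W)\bigr\}\le C'\bigl(\|\K W\|^2+\|\p_\tau S\|^2+\|S_0\|^2\bigr).
\]
We also have $\|S(\tau)\|^2\le\pi\int_0^\tau\|\p_\tau S\|^2d\tau$. Proposition \ref{p:coer} and Gronwall's lemma now give \eqref{energy}. For the plasma part alone, coercivity follows directly from \eqref{hess}.
\end{proof}

\section{Solvability of the linearized problem and higher-order estimates}
\label{sec:6}

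We introduce the vector fields
\[
Z_0=\p_\tau,\quad Z_1=\p_{\phi_1},\quad Z_2=\p_{\phi_2},\quad Z_{2+j}=(\cos2\theta-\cos2\theta_0)\,e_j\quad(j=1,2,3).
\]
Every smooth vector field tangent to $\mathcal{S}$ is a combination of them with smooth coefficients.

Let $\lambda\ge1$ be a parameter. In this section and the next, $\Phi=O(\varrho)$ means that for every $m$, every product of $m$ of the operators $\lambda^{-1}Z_i$, $\lambda^{-4}e_j$ maps $\Phi$ to a function bounded by $C_m\varrho$. On $\mathcal{S}$ only the operators $\lambda^{-1}Z_i$ are used. Whenever one such bound is deduced from others, each constant in the conclusion depends on finitely many constants in the hypotheses and on finitely many derivatives of the parameters. It does not depend on $\lambda$ or $\varrho$.

This notation is compatible with products, smooth functions, integration in $\tau$ and restriction to $\mathcal{S}$. It is also compatible with $\mathcal{E}$, because $z\p_z$ commutes with dilations. One derivative costs at most a factor $\lambda^4$.

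\begin{proposition}
Under assumption \eqref{small}, problem \eqref{lin} has a unique smooth flat solution. If $\p^\gamma U=O(1)$ for $|\gamma|\le6$ and $s=O(\varrho)$, then $(\zeta,f)=O(\lambda^9\varrho)$.
\label{p:lin}
\end{proposition}

\begin{proof}
Uniqueness follows from \eqref{green} and \eqref{energy}. By linearity we may assume that $\varrho=\lambda^{-1}$. Note that $\A$ and its first and second derivatives are $O(1)$.

We let $Z_i$ act on $\zeta$ as the Lie derivative acts on $i_\zeta\vol$, i.e., by $\Lie_{Z_i}\zeta=[Z_i,\zeta]+(\div Z_i)\zeta$. For $i\le2$ it acts on $\alpha$ by the Lie derivative. Then
\[
\div\Lie_{Z_i}\zeta=Z_i\,\div\zeta+(\div Z_i)\,\div\zeta .
\]
The normal component of $\Lie_{Z_i}\zeta$ on $\Sigma$ is $Z_i\varphi$ for $i\le2$ and zero for $i\ge3$. Since $[B,Z_i]$ is tangent to $\Sigma$, and $\mathcal{R}$ commutes with $Z_0,Z_1,Z_2$, we have
\begin{equation}
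\K(\Lie_{Z_i}W)=Z_i\K W+c\,\K W+\sum_jc\,Z_j\zeta . \label{comm}
\end{equation}
This holds in full for $i\le2$, and for the plasma part for all $i$. The last sum occurs only in the plasma part. In Steps 1 and 2, $c$ stands for smooth $\tau$-independent matrices which do not depend on $U$ and are bounded with all derivatives uniformly in $\varepsilon$.

For a word $I=(i_1,\ldots,i_m)$ we put $|I|=m$ and $Z^I=Z_{i_1}\cdots Z_{i_m}$, and we write $\zeta_I$, $W_I$ for the iterated Lie derivatives. We call $I$ {\it coupled} if all its letters belong to $\{0,1,2\}$. For the other words $\zeta_I\cdot n=0$ on $\Sigma$, and $\K W_I$ will mean just $K\zeta_I$.

\smallskip
{\it Step 1: existence for $\varepsilon>0$.} Now $\|\cdot\|_{\mathbb{V}}$ is equivalent to the norm of $H^1\times H_0({\rm curl})$. This space contains an increasing sequence of finite-dimensional subspaces, invariant under translations in $(\phi_1,\phi_2)$, whose union is dense: take the spans of the Fourier components of a countable dense set. On each subspace, \eqref{weak2} is a linear system of ordinary differential equations with a positive mass matrix. It has a smooth flat solution.

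For fixed $\varepsilon$, the last sum in \eqref{comm} is itself a combination of components of $\K W$. We repeatedly replace $W'$ by $\Lie_{Z_i}W'$, $i\le2$, and integrate by parts. For coupled $I$ this shows that $W_I$ satisfies \eqref{abstract}, where $S_0=0$ and $S$ is a smooth combination of derivatives of ${\bf s}$ and of $\K W_{I'}$ with coupled $I'$, $|I'|<|I|$. Estimate \eqref{energy} and Gronwall's lemma bound all these $\K W_I$ independently of the subspace. A weak limit solves \eqref{weak}, is flat, and has $W_I\in C^\infty([0,\pi];H^1\times H_0({\rm curl}))$ for all coupled $I$.

Testing with $W'=(0,\alpha')$ gives $i_\tau(d{*}f-s_2)=0$. The form $d{*}f-s_2$ is closed, so it is independent of $\tau$. It is also flat, hence
\begin{equation}
df=0,\qquad d{*}f=s_2\qquad\mbox{in the interior of }\mathcal{Q}^-. \label{maxlin}
\end{equation}
If $\varphi'=0$, then $\psi'$ vanishes on $\Sigma$, and by \eqref{maxlin} the vacuum terms in \eqref{weak} cancel. Thus the plasma part of \eqref{weak2} holds by itself for all $\zeta'$ with $\varphi'=0$.

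In particular, $\zeta$ solves a second-order system whose purely spatial part is strongly elliptic, and all its $\tau$-derivatives belong to $H^1$. Interior elliptic regularity shows that $\zeta$ is smooth inside $D^+$. Near $\Sigma$ we solve the system for $\p_\theta^2\zeta$ and use the known regularity in $(\tau,\phi_1,\phi_2)$. Hence $\zeta\in C^\infty(\mathcal{Q}^+)$.

\smallskip
{\it Step 2: tangential estimates independent of $\varepsilon$.} Let $P=\A\K W-{\bf s}$, and let $P^+$ be its plasma part. We claim that for coupled $I$
\begin{equation}
\int_0^\pi\Bigl(Z^IP+\sum_{I'}c\,Z^{I'}P,\ \K W'\Bigr)d\tau=\sum_{|I'|\le|I|}\int_0^\pi(c\,Z^{I'}P^+,\zeta')\,d\tau, \label{diffweak}
\end{equation}
where on the left $I'$ runs over the proper subwords of $I$. For any $I$, we claim the plasma part of \eqref{diffweak} for test functions with $\varphi'=0$. Both claims follow by induction on $|I|$: replace a smooth $W'$ by $\Lie_{Z_i}W'$, use \eqref{comm}, and integrate by parts along $Z_i$ and the $Z_j$. No boundary terms arise, because these fields are tangent to $\mathcal{S}$.

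Iteration of \eqref{comm} also gives
\[
Z^I\K W=\K W_I+\sum_{|I'|<|I|}c\,\K W_{I'}+\sum_{|I'|\le|I|}c\,\zeta_{I'} ,
\]
again in the plasma part only if $I$ is not coupled. So \eqref{diffweak} is equation \eqref{abstract} for $W_I$, or its plasma version for $\zeta_I$. Here $S_0=\sum c\,Z^{I'}P^+$. Up to factors $c$, the source $S$ is a sum of terms
\[
(Z^{I''}\!\A)\,\K W_{I'}\ \ \mbox{with}\ |I'|<|I|,\qquad (Z^{I''}\!\A)\,\zeta_{I'},\qquad Z^{I'}{\bf s},
\]
where always $|I'|+|I''|\le|I|$.

Put $e_m=\sum_{|I|\le m}\lambda^{-2|I|}\|\K W_I\|^2$. For nonempty $I''$ we have $|Z^{I''}\!\A|\le C\lambda^{|I''|-1}$. Moreover, $\p_\tau\K W_{I'}=\K W_{(0,I')}$, and $\p_\tau\zeta_{I'}$ is a component of $K\zeta_{I'}$. Since ${\bf s}=O(\lambda^{-1})$, it follows that
\[
\lambda^{-2|I|}\bigl(\|\p_\tau S\|^2+\|S_0\|^2\bigr)\le C_m(e_m+1),\qquad |I|\le m .
\]
By \eqref{energy} and Gronwall's lemma, $e_m\le C_m$ uniformly in $\varepsilon$ and $\lambda$. A weak limit as $\varepsilon\to0$ is flat, obeys the same bounds, and satisfies \eqref{weak} with $\varepsilon=0$. In the interior it satisfies \eqref{maxlin} and $\mathbb{L}\zeta=s_1$.

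In the rest of the proof, ``bounded'' means bounded in $L_\infty(0,\pi;L_2)$ uniformly in $\lambda$. We show that every product of the operators $\lambda^{-1}Z_i$, $\lambda^{-4}e_j$ maps $(\zeta,f)$ to a bounded function. For $\zeta$ away from $\Sigma$ this is already contained in Step 2.

\smallskip
{\it Step 3: the vacuum field.} The covector $d\theta$ is not null, so the map $f\mapsto(d\theta\wedge f,\,d\theta\wedge*f)$ is injective. Away from the circle $\theta=\pi/2$, system \eqref{maxlin} therefore expresses $\p_\theta f$ through $Z_0f,Z_1f,Z_2f,f$ and $s_2$, with coefficients $O(1)$. The claim follows there from Step 2 by induction on the number of $\theta$-derivatives.

Near that circle $X$ is the identity. There \eqref{maxlin} expresses the curl and the divergence of the electric and magnetic parts of $f$ through $\p_\tau f$ and $s_2$. The claim follows by induction from interior elliptic estimates with fixed coefficients.

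\smallskip
{\it Step 4: normal derivatives in the plasma.} We work in the collar $0\le z=\theta_0-\theta\le b$. We denote by $\Z^j$ any operator of order at most $j$ in the fields $Z_i$ whose coefficients are $O(1)$ together with their first derivatives.

Since $L_{JJ}<0$, we can express $\div\zeta$ through $\varpi,\p_\tau\zeta,B\zeta$ and $\zeta$. We substitute this into $\mathbb{L}\zeta=s_1$ and multiply by $J^{-1}(dX)^{\sf T}$. In the orthonormal frame along $\p_\theta,\p_{\phi_1},\p_{\phi_2}$ we obtain
\begin{equation}
M_0\p_\tau^2\zeta+M_1B\p_\tau\zeta-M_2B^2\zeta+\nabla\varpi=\Z^1\varpi+\Z^0(\p_\tau\zeta,B\zeta,\zeta,s_1). \label{schur}
\end{equation}
The matrices $M_i$ come from the Schur complement of $L_{JJ}$ in $L''$. They are symmetric, and $M_0,M_2$ are positive definite by \eqref{hess}.

Write $\zeta=(\zeta^\theta,\zeta^{\rm tan})$. The expression for $\div\zeta$ and the normal component of \eqref{schur} give
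\begin{equation}
\p_\theta(\zeta^\theta,\varpi)=\Z^2\zeta+\Z^1\varpi+\Z^0s_1 . \label{nonchar}
\end{equation}
The tangential components of \eqref{schur} give a system for $\W=(\p_\tau\zeta^{\rm tan},B\zeta^{\rm tan},\zeta^{\rm tan})$:
\begin{equation}
\p_\tau\W+M\,B\W+\Z^0\W=\Psi:=\Z^2\zeta^\theta+\Z^1\varpi+\Z^0s_1 . \label{char}
\end{equation}
The matrix $M$ is symmetrized by ${\rm diag}\,(M_0^{\rm tan},M_2^{\rm tan},1)>0$, where $M_i^{\rm tan}$ is the tangential block of $M_i$.

Let $\p_*=\lambda^{-4}\p_\theta$. Call a function {\it $j$-bounded} if all operators $\lambda^{-|I|}Z^I\p_*^i$ with $i\le j$ map it to bounded functions. The order of the factors does not matter, since $[\p_\theta,Z_i]$ is a combination of $\p_\theta,Z_1,Z_2$. By Step 2, $\zeta$ and $\varpi$ are 0-bounded. Suppose that they are $j$-bounded. By \eqref{nonchar}, $\lambda^2\p_*(\zeta^\theta,\varpi)$ is $j$-bounded. Hence $\zeta^\theta$ and $\varpi$ are $(j+1)$-bounded, and $\p_*\Psi$ is $j$-bounded.

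The functions $\W_I=\lambda^{-|I|}Z^I\p_*^{j+1}\W$ are smooth for $z>0$. We differentiate \eqref{char}. Each commutator term with at most $j$ normal derivatives of $\W$ carries a factor $\lambda^{-4}$, and $\lambda^{-4}\Z^1\W=\lambda^{-4}\Z^2\zeta$ is $j$-bounded. In the other commutator terms we use that the first derivatives of the coefficients are $O(1)$. Thus, for $|I|\le m$,
\[
|\p_\tau\W_I+M\,B\W_I|\le C_m\sum_{|I'|\le m}|\W_{I'}|+(\mbox{a bounded function}).
\]
We multiply $\W_I$ by $\chi_0(z)\rho$, where $\rho=z/(z+\sigma)$ and $\sigma>0$. The products and their $Z$-derivatives belong to $L_2$ by the induction hypothesis, because $z\p_\theta$ is tangent to $\Sigma$. Since $B$ is tangent to $\Sigma$, we have $|B\rho|\le C\rho$ uniformly in $\sigma$, and the energy identity for the symmetrized system has no boundary term. The terms containing $\chi_0'$ are supported away from $\Sigma$ and are bounded by Step 2. Gronwall's lemma and the limit $\sigma\to0$ show that $\W_I$ is bounded. So $\zeta^{\rm tan}$ is $(j+1)$-bounded, and the induction is complete.

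\smallskip
{\it Step 5: conclusion.} By the embedding $H^2(D^\pm)\subset C^0$, the pair $(\zeta,f)$ is smooth and is $O(\lambda^8)=O(\lambda^9\varrho)$. The smooth form $f+d(\psi\beta)=d\alpha$ has zero trace because $\alpha$ takes values in $H_0({\rm curl})$. The last condition in \eqref{lin} follows by comparing \eqref{green} with \eqref{weak}.
\end{proof}

\section{Nash-Moser iteration}
\label{sec:7}

\begin{proposition}
For every $l$ there are $k$, $\delta_0$ and $C$ such that, for compatible $(k,\delta)$-close data with $\delta\le\delta_0$, problem \eqref{red} has a smooth solution $U$ with $U-U_0$ flat and $\|U\|_{C^l}\le C\delta$.
\label{p:nm}
\end{proposition}

\begin{proof}
{\it Step 1: one Newton step.} Let $U-U_0$ be flat, let $U$ satisfy the assumptions of Proposition \ref{p:lin}, and let $\P(U)=O(\varrho)$. We solve \eqref{lin} with the flat source
\[
s=-\Bigl(\P_1,\ d\int_0^\tau\P_2\,d\tau,\ \P_3\Bigr)=O(\lambda^4\varrho)
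\]
and recover $V$ as in \eqref{recover}. Then $(\zeta,f)=O(\lambda^{13}\varrho)$ and $V=O(\lambda^{17}\varrho)$. Hence $\p^\gamma V=O(\lambda^{d_0}\varrho)$ for $|\gamma|\le6$, where $d_0=41$. The field $Y$ vanishes near the support of $d{*}\F_Q$. So \eqref{gauss} and \eqref{lin23} give
\[
\P(U)+\P'(U)V=(0,\ -i_\tau\Lie_Ys_2,\ Y^{\rm tan}\P_3)=O(\lambda^{2d_0}\varrho^2).
\]
If $\lambda^{d_0}\varrho\le1$ and $U+V$ satisfies \eqref{small}, Taylor's formula yields $\P(U+V)=O(\lambda^{2d_0}\varrho^2)$.

\smallskip
{\it Step 2: smoothing.} We use linear operators $\mathbb{S}_\lambda$ which preserve flatness and the zero trace of the second component, and satisfy
\begin{equation}
\|\mathbb{S}_\lambda V\|_{C^{j+m}}\le c_{j,m}\lambda^m\|V\|_{C^j},\qquad \|V-\mathbb{S}_\lambda V\|_{C^j}\le c_{j,m}\lambda^{-m}\|V\|_{C^{j+m}} . \label{smooth}
\end{equation}
To construct them, take a Schwartz function supported in $[0,\infty)$ with integral 1 and all higher moments zero. It exists because the moments of such functions can be prescribed arbitrarily \cite{Du}. Extend $V$ by zero to $\tau<0$ and convolve it in $\tau$ with this kernel at scale $\lambda^{-1}$. Only past values of $V$ are used. Then extend each component to $S^3$ and apply the standard smoothing operators in $y$. Finally, subtract from the second component its trace on $\Sigma$ multiplied by $\chi_0(\theta-\theta_0)$. This last operation is a projection bounded in every $C^j$.

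\smallskip
{\it Step 3: the iteration.} Let $l'\ge6$ be an integer to be chosen later, and let $N=8(d_0+l'+1)$. We put
\[
\lambda_0=(C_0\delta)^{-1/N},\qquad \lambda_{j+1}=\lambda_j^5,\qquad U_{j+1}=U_j+\mathbb{S}_{\lambda_{j+1}}V_j ,
\]
where $V_j$ is the sum of three consecutive Newton corrections starting from $U_j$. We prove by induction that, for small $\delta$,
\begin{equation}
\|\P(U_j)\|_{C^0}\le\lambda_j^{-N},\qquad \|V_i\|_{C^6}\le\lambda_i^{-1}\quad\mbox{for } i<j . \label{induct}
\end{equation}
For $j=0$ this is Proposition \ref{p:approx}.

Assume \eqref{induct} and let $\lambda=\lambda_j$. By \eqref{smooth}, $U_j$ satisfies \eqref{small} with $\kappa/2$ in place of $\kappa$, and
\[
\|U_j\|_{C^{6+m}}\le(\|U_0\|_{C^{6+m}}+c_{6,m})\lambda^m\qquad\mbox{for all } m .
\]
Hence $\p^\gamma U_j=O(1)$ for $|\gamma|\le6$, and $\|\P(U_j)\|_{C^m}\le C_m\lambda^m$, with constants independent of $j$. Interpolation between $C^0$ and $C^{mN}$ gives $\|\P(U_j)\|_{C^m}\le C_m\lambda^{m+1-N}$. Thus $\P(U_j)=O(\lambda^{1-N})$.

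Each Newton step squares the number $\lambda^{2d_0}\varrho$. If $\lambda_0$ is large, all three steps are allowed, and
\begin{equation}
\p^\gamma V_j=O(\lambda^{d_0+1-N})\quad(|\gamma|\le6),\qquad \P(U_j+V_j)=O(\lambda^{8(2d_0+1-N)})=O(\lambda^{-6N}). \label{three}
\end{equation}
In particular, $\|V_j\|_{C^{2+m}}\le C_m\lambda^{4m}$. By \eqref{smooth} with $m=6N$,
\[
\|V_j-\mathbb{S}_{\lambda^5}V_j\|_{C^2}\le C\lambda^{-6N}.
\]
Consequently,
\begin{equation}
\|\P(U_{j+1})\|_{C^0}\le C\lambda_j^{-6N}=C\lambda_{j+1}^{-6N/5}. \label{gain}
\end{equation}
For large $\lambda_0$, \eqref{three} and \eqref{gain} imply \eqref{induct} for $j+1$. Only finitely many constants enter the conditions on $\lambda_0$. They depend on finitely many norms of $U_0$ and of the parameters. By Proposition \ref{p:approx} they are uniform in the data once $k$ is large enough.

\smallskip
{\it Step 4: convergence.} Suppose that the sequence just constructed satisfies $\|\P(U_j)\|_{C^0}\le C\lambda_j^{-N'}$ for all $j$, with some integer $N'\ge N$. The same estimates then give \eqref{three} and \eqref{gain} with $N'$ in place of $N$ and other constants. So the bound holds with $N'+1$, and hence with every $N'$. It follows that $\|V_j\|_{C^m}$ decays faster than any power of $\lambda_j$, for every $m$. Thus $U_j$ converges in $C^\infty$ to a solution $U$, and $U-U_0$ is flat. By \eqref{three} and the choice of $N$,
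\[
\|U\|_{C^{l'}}\le C\delta+C\sum_j\lambda_j^{4l'+d_0+1-N}\le C\delta^{1/2}.
\]

To improve the exponent, let $\bar\P$ be the operator $\P$ with the equilibrium parameters. Since $\P(U)=0$ and $\bar\P(0)=0$, Taylor's formula and Proposition \ref{p:approx} give $\|\bar\P'(0)(U-U_0)\|_{C^{l'-2}}\le C\delta$. At the equilibrium the terms omitted from \eqref{lin23} vanish. So the good unknowns of $U-U_0$ solve \eqref{lin} there, with a source of norm at most $C\delta$ in $C^{l'-3}$. Proposition \ref{p:lin} with $\lambda=1$ yields $\|U-U_0\|_{C^l}\le C\delta$, provided that $l'$ is large enough in terms of $l$.
\end{proof}

\section{Return to Minkowski space-time and uniqueness}
\label{sec:8}

We now restore the tildes and finish the proof of Theorem \ref{t1}.

\smallskip
{\it Existence and assertion} (a). The reflection $\tau\mapsto-\tau$ preserves the equations and the equilibrium. So Proposition \ref{p:nm} also gives a solution on $[-\pi,0]$. The two solutions have the same Taylor series at $\tau=0$, and together they form a smooth solution on $[-\pi,\pi]$. The set $\mathcal{M}$ lies in $[-\pi,\pi]\times S^3$ and does not meet the line $\vartheta=\pi$. By Proposition \ref{p:equiv} and conformal invariance, we obtain a smooth solution of \eqref{rmhd}--\eqref{bc} on all of $\mathbb{R}^{1+3}$. The estimate in (a) follows from \eqref{fields} and Proposition \ref{p:nm} with $l+1$ in place of $l$.

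\smallskip
{\it Assertion} (b). The world lines $\tau\mapsto\X(\tau,y)$, $y\in D^+$, are timelike. They stay in the set where
\[
\omega r=\sin\vartheta\ge\cos\theta\ge\cos(\theta_0+b)>0 .
\]
Each of them therefore crosses both null hypersurfaces $\{\pm\tau+\vartheta=\pi,\ 0<\vartheta<\pi\}$ exactly once and transversally. Between the crossings, $t=\omega^{-1}\sin\tau$ increases from $-\infty$ to $+\infty$ with nonzero derivative. Hence $\Omega^+(t)$ is diffeomorphic to $D^+$.

The lower bound on $\omega r$ gives $\la|t|-r\ra\le2/\cos(\theta_0+b)$. So $\omega$ is comparable to $\la t\ra^{-1}$ in the plasma, and the bounds on $p=\omega^4\tilde p$ follow. The covector $dt$ is timelike, and the plasma speed on the cylinder is at most $1/2$. Thus $\Gamma=\omega\,dt(\tilde u)$ is comparable to $\omega\,\p_\tau t=\frac12\omega(1+t^2+r^2)$, that is, to $\la t\ra$.

The form $\F-\F_Q$ has bounded components in the coframe made of $d(\tau\pm\vartheta)=2\la t\pm r\ra^{-2}d(t\pm r)$ and two angular 1-forms of Euclidean length $\omega$. This gives the first term in the bound for the vacuum field. The second term bounds $\F_Q$, since $r^2\ge1+t^2$ on its support.

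\smallskip
{\it Assertion} (c). Since $(t+r)^{-1}=\cot\frac12(\tau+\vartheta)$ and $t-r=\tan\frac12(\tau-\vartheta)$, the functions $(1/t,\,t-r,\,x/r)$ are smooth coordinates on the cylinder near $\{\tau+\vartheta=\pi,\ 0<\vartheta<\pi\}$. This hypersurface is $\{1/t=0\}$, and the interface is transversal to it. The function $t\omega=\sin\tau$ is smooth, and hence so are $t^4p=(t\omega)^4\tilde p$ and $\Gamma/t=-t\omega\,\tilde u(1/t)$. The Cartesian components of the wedge product of two coordinate differentials are smooth multiples of $1/t$. This proves (c) as $t\to+\infty$, and the case $t\to-\infty$ is symmetric.

\smallskip
{\it Uniqueness.} Suppose that a second smooth solution coincides with ours for $0\le t\le t_0$, and exists a little longer. By continuity and time reversal it suffices to show that the two coincide a little longer. By uniqueness for the Maxwell equations, they can differ only in the causal future of $\Omega^+(t_0)$.

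Choose a smooth spacelike graph over $S^3$ in $[0,\pi)\times S^3$ which coincides with $\{t=t_0\}$ outside a small neighborhood of $\vartheta=\pi$. Its preimage under $\X$ is a graph $\tau=\Upsilon(y)$ with $|\nabla\Upsilon|\le1+C\kappa$. Put $\tau'=\tau-\Upsilon(y)$, and consider a thin slab $0\le\tau'\le\tau_1$. There the difference of the two solutions is supported near the plasma, and we extend it by zero.

We first check that Section \ref{sec:5} applies in the coordinates $(\tau',y)$, with $\mathcal{R}$ and $\K$ acting at fixed $\tau'$, and with $\kappa$ independent of $\Upsilon$. Formula \eqref{green} does not depend on the coordinates. In the form ${\sf k}$, the principal part in the plasma is unchanged. If $W$ is independent of $\tau'$, then
\[
f=h-\psi\,d\tau'\wedge\p_\tau\beta_1-d(\psi\beta_0)\wedge d\tau ,
\]
where $h=d_y(\alpha-\psi\beta_1)$ is computed at fixed $\tau'$. As $|\nabla\Upsilon|\le2$, we have $\|f-h\|\le C\kappa\|\psi\|_{H^1}$. So \eqref{k1} and \eqref{front} hold with uniform constants.

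By \eqref{hess}, the plasma part of ${\sf m}$ is now, up to an error $C\kappa\|\zeta\|^2$, the integral of
\[
4\bar p\,|\zeta|^2-\tfrac43\bar p\,(\zeta\cdot\nabla\Upsilon)^2+|\zeta\times\bar H|^2-|\nabla\Upsilon\times(\zeta\times\bar H)|^2\ge\bigl(\tfrac83\bar p-C\kappa\bigr)|\zeta|^2 .
\]
Its vacuum part is the integral of $-J\la d\tau'\wedge a_1,d\tau'\wedge a_1\ra$, where $a_1=\alpha-\psi(\beta_1+\beta_0\,d\Upsilon)$ is spatial. This is positive definite in $a_1$ because $d\tau'$ is timelike. Hence \eqref{energy} holds in the slab, with a constant depending on $\Upsilon$.

Now write the second solution in the form \eqref{fields}, with the same $\nu$ and $B$. Let $\dot\eta$ be the difference of the two fields $\eta$. We extend it to $S^3$ by applying $\mathcal{E}$ at fixed $\tau'$; the formulas of Section \ref{sec:4} hold for any smooth extension. Let $\dot G$ be the difference of the two forms $G$, and define $(\zeta,f)$ from $(\dot\eta,\dot G)$ as in Section \ref{sec:4}. These functions vanish to infinite order at $\tau'=0$. For $t_0>0$ this is clear, and for $t_0=0$ it holds because the data determine the Taylor series.

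Both solutions satisfy $\P_1=0$, $\P_3=0$ and $d{*}G=-d{*}\F_Q$. By Taylor's formula, $(\zeta,f)$ therefore solves \eqref{lin} with $\|s\|_{C^1}\le C\|(\zeta,f)\|_{C^3}^2$. Let $\mathcal{N}$ be the $L_2$ norm of $(\zeta,f)$ over the slab. Extended by zero to $\tau'<0$, the pair $(\zeta,f)$ is smooth, so interpolation gives $\|(\zeta,f)\|_{C^3}\le C\mathcal{N}^{2/3}$. Then \eqref{energy} yields
\[
\mathcal{N}\le C\mathcal{N}^{4/3},
\]
with $C$ independent of small $\tau_1$. Since $\mathcal{N}\to0$ as $\tau_1\to0$, we conclude that $\mathcal{N}=0$ for small $\tau_1$. Theorem \ref{t1} is proved. \hfill$\Box$

\section{Concluding remarks}
\label{sec:9}

Theorem \ref{t1} makes no assumption on the spectrum of the equilibrium on $S^3$. An instability with a finite growth rate has only a finite conformal time in which to act, so the expansion keeps it small. Only violent instability has to be excluded, and the non-collinearity condition in \eqref{equil} does this. That condition also dictates the topology, since a closed surface in $\mathbb{R}^3$ with a nowhere vanishing tangent field is a union of tori.

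Proposition \ref{p:nm} concerns the cylinder itself. It therefore gives global solutions in other fixed space-times conformal to a part of $[-\pi,\pi]\times S^3$. With $Q=0$, this includes de Sitter space, which corresponds to $|\tau|<\pi/2$.

Our result is limited to the ultrarelativistic equation of state and to data near the backgrounds \eqref{back}. A rest-mass term in the energy density breaks conformal invariance and becomes singular at null infinity. The global behavior of such a plasma is not addressed here, and neither is self-gravitation.

\end{document}
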